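# The similarity problem for J‑nonnegative Sturm–Liouville operators with arbitrary weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L\ge0$ be a self-adjoint operator in an $L^2$ space whose semigroup preserves positivity, and let $J$ be multiplication by any measurable function with values $\pm1$. We prove that $JL$ is similar to a self-adjoint operator if and only if $\|(JL-iy)^{-1}\|\le C/y$ for $y>0$. For Sturm–Liouville operators we turn this into an explicit necessary and sufficient condition on the coefficients, with no symmetry assumption and no restriction on the sign changes of the weight. We also characterize the Riesz basis property of every regular indefinite Sturm–Liouville problem with self-adjoint boundary conditions. The main tool is a $T(b)$ theorem that needs no metric, no doubling condition and no kernel bounds.

## 1. Introduction

### 1.1. The problem and previous results

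Consider
$$-(pu')'+qu=\lambda ru, \tag{1.1}$$
where $1/p,q,r$ are real and locally integrable, $p>0$ and $r\neq0$ almost everywhere. The associated operator in $L^2(|r|dx)$ is $A=JL$. Here $J$ is multiplication by $\operatorname{sgn}r$ and $L$ is the self-adjoint operator with weight $|r|$. One calls $A$ *$J$‑nonnegative* if $L\ge 0$.

The similarity problem asks when $A$ is similar to a self-adjoint operator. For discrete spectrum, the corresponding question is whether there is a Riesz basis of root functions. Both questions come from half-range expansions for forward–backward diffusion equations.

Beals [1] and Ćurgus and Langer [6] gave sufficient conditions. Volkmer [20] showed that the Riesz basis property can fail, and Karabash and Kostenko [10] showed that similarity can also fail at the spectral point $0$. Karabash, Kostenko and Malamud [11] gave a sufficient condition in terms of Weyl functions for one turning point (sign change of $r$). They applied it to short-range, periodic and infinite-zone potentials. The strongest characterizations known to me are these.

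* Parfenov [16] characterized the Riesz basis property for **odd** weights with one turning point. For non-odd weights he found a sufficient condition and a different necessary one [16, 17]; see [5, §3.1].
* Kostenko [12] solved the similarity problem for one turning point, **odd** $r$ and even $p,q$. In that case he proved that similarity is equivalent to linear resolvent growth. He records the Riesz basis problem without symmetry as open.
* Ćurgus, Fleige and Kostenko [5] treated finitely many turning points for locally **odd-dominated** weights.
* For **one turning point** and $q=0$, Ćurgus, Derkach and Trunk [4] obtained a criterion in terms of Weyl functions. They converted it into a criterion on the coefficients when the primitive of the weight is **slowly varying** on both sides.

For partial differential operators there are sufficient conditions; see for example [18]. I know of no earlier criterion on the coefficients for general weights, even with one turning point.

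### 1.2. The abstract theorem

We use the following hypothesis.

> **(H)** $(X,m)$ is a $\sigma$‑finite measure space, $L\ge0$ is self-adjoint in $H=L^2(X,m)$, and for every $t>0$ the operator $R_t=(1+tL)^{-1}$ maps nonnegative functions to nonnegative functions.

Write $\mathcal E[g]=\|L^{1/2}g\|^2$. By the first Beurling–Deny criterion, the positivity in (H) holds when the form is real and $\mathcal E[|g|]\le\mathcal E[g]$. This includes every symmetric Dirichlet form.

Let $J$ be multiplication by a measurable function with values $\pm1$, and let $A=JL$. If the resolvent set $\rho(A)$ is nonempty, then $A$ has real spectrum and a spectral function $E$ [13]. We call $A$

* *regular at $\infty$* if the $E(\Delta)$ are uniformly bounded over compact intervals $\Delta\subset\{|\lambda|\ge1\}$;
* *regular at $0$* if they are uniformly bounded over compact intervals $\Delta\subset\{0<|\lambda|\le 1\}$, and $\ker A=\ker A^2$.

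The boundedness conditions say that $\infty$, respectively $0$, is not a singular critical point.

Put
$$\|k\|_{*,t}=\|R_t^{1/2}k\|=\sup\{|(k,\psi)|:\ \|\psi\|^2+t\mathcal E[\psi]\le1\}.$$
Let $K(t)\le\infty$ be the best constant in
$$\|g\|\le K(t)\Big(\sqrt{t\mathcal E[g]}+\|Jg\|_{*,t}\Big),\qquad g\in\operatorname{dom}L^{1/2}. \tag{1.2}$$

**Theorem 1.** *Under (H), the following are equivalent.*

1. *$A$ is similar to a self-adjoint operator.*
2. *$iy\in\rho(A)$ for all $y>0$, and $\sup_{y>0}y\|(A-iy)^{-1}\|<\infty$.*
3. *$\sup_{t>0}K(t)<\infty$.*

*Moreover, suppose $\rho(A)\ne\emptyset$. Then $A$ is regular at $\infty$ if and only if $K(t)=O(1)$ as $t\to0$. It is regular at $0$ if and only if $K(t)=O(1)$ as $t\to\infty$.*

Without positivity the theorem is false (§7.4).

### 1.3. Sturm–Liouville operators

Let $L\ge 0$ be the Friedrichs realization for (1.1). In the limit point case, which is the setting of [11], it is the only self-adjoint realization. By Jacobi's classical criterion, (1.1) has a positive solution $\phi$ at $\lambda=0$. The substitution
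$$s=\int_{x_0}^x\frac{dx}{p\phi^2},\qquad u(x)=\phi(x)g(s) \tag{1.3}$$
is unitary and intertwines the sign operators. It turns the form into $\int|g'|^2ds$ and the weight into $p\phi^4r$.

It therefore suffices to treat
$$A=-\frac1r\frac{d^2}{dx^2}\quad\text{on an open interval }\Omega\subset\mathbb R. \tag{1.4}$$
Here $dm=|r|dx$, and $\mathcal E$ is the closure of $\int|g'|^2dx$ on the space $H^1_c(\Omega)$ of compactly supported $H^1$ functions. Hypothesis (H) holds.

Let $W$ be a primitive of $r$. For a compact interval $I$, let $kI$ be the concentric interval of length $k|I|$, and put
$$\tau(I)=|I|\,m(I).$$
Call $I$ *admissible* if $3I\subset\Omega$ and $m(I)>0$. For admissible $I$ set
$$\omega(I)=\frac1{m(I)}\Big(\frac1{|I|}\min_{c\in\mathbb R}\int_{3I}|W-c|^2dx\Big)^{1/2}.$$
Thus $\omega(I)$ is small when the positive and negative parts of $r$ nearly cancel at the scale of $I$. Infima and lower limits below are taken over admissible intervals, with $\inf\emptyset=\infty$.

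**Theorem 2.** *Let $r\in L^1_{\rm loc}(\Omega)$ be real and nonzero a.e. The operator (1.4) is similar to a self-adjoint operator if and only if*
$$\inf_I\omega(I)>0 .$$
*If $\rho(A)\neq\emptyset$, then $A$ is regular at $\infty$ if and only if $\liminf_{\tau(I)\to0}\omega(I)>0$, and regular at $0$ if and only if $\liminf_{\tau(I)\to\infty}\omega(I)>0$.*

For one turning point the criterion simplifies. Suppose $0\in\Omega$ and $xr(x)>0$ a.e. For $x>0$ and $0<\varepsilon<1$ put
$$W_\pm(x)=\int_0^{\pm x}r,\qquad \kappa_\varepsilon(x)=\frac{\min\{W_+(\varepsilon x),W_-(\varepsilon x)\}}{\max\{W_+(x),W_-(x)\}} .$$

**Theorem 3.** *In this case $\rho(A)\ne\emptyset$, and:*

1. *$A$ is regular at $\infty$ if and only if $\limsup_{x\to0}\kappa_\varepsilon(x)<1$ for some $\varepsilon$.*
2. *If $\Omega\neq\mathbb R$, then $A$ is regular at $0$. If $\Omega=\mathbb R$, then $A$ is regular at $0$ if and only if $\limsup_{x\to\infty}\kappa_\varepsilon(x)<1$ for some $\varepsilon$.*

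The condition in part 1 is a reformulation of Parfenov's necessary condition, called (APnec) in [5]. That condition is therefore also sufficient.

Finally, consider a regular problem, not assumed $J$‑nonnegative. After a change of variable it reads
$$-u''+qu=\lambda ru\ \text{ on }(0,1),\qquad q,r\in L^1(0,1),\quad r\ne0\text{ a.e.} \tag{1.5}$$
Impose any self-adjoint boundary conditions. The form domain $V\subset H^1(0,1)$ is of one of two types (see [5, §2] and [6, §2.2]). In each case we extend $r$ to an interval $\widetilde\Omega$.

* *Separated type.* At each endpoint either $u=0$ is imposed, or the endpoint is free. Extend $(0,1)$ to infinity beyond each free endpoint, and put $r=0$ there.
* *Coupled type.* $V=\{u\in H^1:u(1)=\gamma u(0)\}$ with $\gamma\neq0$. Put $\widetilde\Omega=(0,1+|\gamma|^2)$ and $r(1+|\gamma|^2x)=|\gamma|^{-4}r(x)$ for $0<x<1$.

**Theorem 4.** *The space $L^2((0,1),|r|dx)$ has a Riesz basis of root functions of (1.5) if and only if the extended weight on $\widetilde\Omega$ satisfies $\liminf_{\tau(I)\to0}\omega(I)>0$.*

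### 1.4. The T(b) theorem

All these results rest on one estimate.

**Theorem 5.** *Assume (H). Let $b$ be a complex measurable function with $|b|\le1$, and let $M\ge1$. Let $S\subset(0,\infty)$ be a measurable set on which $G_t=(b+tL)^{-1}$ exists and $\|G_t\|\le M$. Then, with an absolute constant $C$,*
$$\int_S\|G_t\,tL\,G_th\|^2\,\frac{dt}t\le CM^8\|h\|^2,\qquad h\in H .$$

**Corollary 6.** *Assume (H), and let $a$ be a complex function with $a,1/a\in L^\infty$. If $aL$ is sectorial, then on the closure of its range it has a bounded $H^\infty$‑calculus of every angle greater than its angle of sectoriality. This applies whenever $\operatorname{ess\,inf}\operatorname{Re}a>0$.*

Results of this kind were proved for $-a\Delta$ by McIntosh and Nahmod [15], and for elliptic operators by Duong and Ouhabaz [8], in settings with heat kernel bounds.

The proof borrows two ideas. Dividing by an average of $b$ comes from classical $T(b)$ theory [7, 19]. The convex function in §2 is a variant of the Bellman function for the Carleson embedding theorem [21], and we run it along a Markov evolution in the spirit of [2]. The additional point is that the resolvent bound itself controls the set where the average of $b$ is small. No geometry is then needed.

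## 2. Proof of Theorem 5

It suffices to prove
$$\sum_{t\in S_0}\|G_t\,tL\,G_th\|^2\le CM^8\|h\|^2 \tag{2.1}$$
for every $s>0$ and every finite set $S_0\subset S\cap s2^{\mathbb Z}$. Integration over $s\in[1,2)$ against $ds/s$ then gives the theorem.

### 2.1. Reduction to the Markov case

We have $G_t\,tL\,G_t=G_t-G_tbG_t$. Also $(b+t(L+\epsilon))^{-1}\to G_t$ in norm as $\epsilon\downarrow0$, for each $t\in S_0$. Replacing $M$ by $2M$, we may therefore assume $L\ge\epsilon>0$.

Choose $f\in H$ with $f>0$ a.e., and put
$$\phi=L^{-1}f=\int_0^\infty e^{-sL}f\,ds\ge0 .$$
Then $\phi>0$ a.e. Indeed, suppose $\phi=0$ on a set $Y$ with $0<m(Y)<\infty$. The continuous nonnegative function $s\mapsto(e^{-sL}f,1_Y)$ then vanishes identically, which is false at $s=0$. Moreover,
$$R_t\phi=\phi-tR_tf\le\phi.$$
The unitary map $g\mapsto g/\phi$ onto $L^2(\phi^2m)$ commutes with multiplication by $b$. So we may assume
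$$m(X)<\infty,\qquad R_t1\le1\quad\text{for all }t>0. \tag{2.2}$$

### 2.2. A paraproduct estimate

For complex $\beta,\xi$ with $|\beta|\le1$, let
$$\mathcal B(\beta,\xi)=\frac{|\xi|^2}{2-|\beta|^2}.$$
In this subsection $F$ is a complex function on the closed unit disc with $|F|\le N$ and Lipschitz constant at most $N$.

**Lemma 7.** *Let $m(X)<\infty$. Let $Q$ be a bounded, self-adjoint, positivity preserving operator with $Q1\le1$. If $|\beta|\le1$ and $g,\xi\in H$, then*
$$\|Q(\beta g)-gQ\beta\|^2\le2((1-Q)g,g), \tag{2.3}$$
$$\|F(\beta)\xi\|^2-\|Q(F(\beta)\xi)\|^2\le20N^2\int\big(\mathcal B(\beta,\xi)-\mathcal B(Q\beta,Q\xi)\big)dm. \tag{2.4}$$

*Proof.* Approximate $\beta$ uniformly and $g,\xi$ in $H$. We may thus assume that all three are constant on the cells of a finite partition $\{Y_j\}$. At almost every $x$, the operator $Q$ acts on such functions by summing their values with the weights $(Q1_{Y_j})(x)$. These weights are nonnegative and have total at most $1$.

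The Cauchy–Schwarz inequality gives the pointwise bound
$$|Q(\beta g)-gQ\beta|^2\le Q|g|^2-2\operatorname{Re}(\bar g\,Qg)+|g|^2Q1 .$$
Integrating, and using $Q=Q^*$ and $Q1\le1$, proves (2.3).

For (2.4), first let $(\beta,\xi)$ be a finitely valued random vector with $|\beta|\le1$ and mean $(\beta_0,\xi_0)$. Put $w=2-|\beta|^2$ and $v=\xi/w$, and define $w_0,v_0$ in the same way from $(\beta_0,\xi_0)$. Since $\mathbb Ew=w_0-\mathbb E|\beta-\beta_0|^2$, expanding the square gives
$$\mathbb E\mathcal B(\beta,\xi)-\mathcal B(\beta_0,\xi_0)=\mathbb E\big(w|v-v_0|^2+|v_0|^2|\beta-\beta_0|^2\big).$$
The function $(2-|z|^2)F(z)$ is bounded by $2N$ and is $4N$‑Lipschitz. Hence
$$|F(\beta)\xi-F(\beta_0)\xi_0|\le2N|v-v_0|+4N|v_0||\beta-\beta_0| .$$
As $w\ge1$, it follows that
$$\operatorname{Var}(F(\beta)\xi)\le20N^2\big(\mathbb E\mathcal B(\beta,\xi)-\mathcal B(\beta_0,\xi_0)\big).$$

Apply this with the weights $(Q1_{Y_j})(x)$, placing any missing mass at $(0,0)$. We get
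$$20N^2\mathcal B(Q\beta,Q\xi)-|Q(F(\beta)\xi)|^2\le Qk,$$
where $k=20N^2\mathcal B(\beta,\xi)-|F(\beta)\xi|^2\ge0$. Since $\int Qk\,dm\le\int k\,dm$, this proves (2.4). ∎

Put $e_t(g)=((1-R_t)g,g)^{1/2}$, and note that $\|(1-R_t)g\|\le e_t(g)$.

**Lemma 8.** *Under (H) and (2.2), for every $s>0$,*
$$\sum_{t\in s2^{\mathbb Z}}e_t\big(F(R_tb)\,R_th\big)^2\le40N^2\|h\|^2 .$$

*Proof.* Let $\Phi(t)=\int\mathcal B(R_tb,R_th)\,dm$. Then $0\le\Phi(t)\le\|h\|^2$. The operator
$$Q=\tfrac12(1+R_{2t})=(1+tL)(1+2tL)^{-1}$$
satisfies the hypotheses of Lemma 7. Also
$$QR_t=R_{2t},\qquad 1-Q^2\ge1-Q\ge\tfrac12(1-R_t).$$
By (2.4), the term with index $t$ is at most $40N^2(\Phi(t)-\Phi(2t))$. The sum telescopes. ∎

### 2.3. An approximate resolvent

Fix $t\in S_0$ and omit it from the notation. Put
$$\beta=Rb,\qquad \xi=Rh,\qquad Tg=(1-R)g+R(bg),\qquad D=1+2M .$$
The resolvent identities $G=R+R(1-b)G=R+G(1-b)R$ give
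$$T^{-1}=1+G(1-b),\qquad\|T^{-1}\|\le D,\qquad G=T^{-1}R. \tag{2.5}$$
By (2.3),
$$\|Tg-\beta g\|\le(1+\sqrt2)e(g)\le3e(g). \tag{2.6}$$
Thus $\|g\|\le D\|\beta g\|+3De(g)$ for every $g\in H$. With $\delta=1/(2D)$ we obtain
$$\|g\|\le6De(g)\qquad\text{if $g$ vanishes where }|\beta|>\delta. \tag{2.7}$$

Define
$$F_1(z)=\frac{\bar z}{\max(|z|,\delta)^2},\qquad F_0(z)=1-zF_1(z)=\Big(1-\frac{|z|^2}{\delta^2}\Big)_+ .$$
Lemma 8 applies to $F_1$ with $N=4D^2$, and to $F_0$ with $N=4D$.

Let $u_j=F_j(\beta)\xi$. Then $\xi=u_0+\beta u_1$, and (2.7) applies to $u_0$. Since
$$T(Gh-u_1)=u_0+(\beta u_1-Tu_1),$$
estimates (2.5)–(2.7) give
$$\|Gh-u_1\|\le6D^2e(u_0)+3De(u_1).$$
Finally, $G\,tL\,Gh=T^{-1}(1-R)Gh$. Therefore
$$\|G\,tL\,Gh\|\le D\big(e(u_1)+\|Gh-u_1\|\big)\le6D^3e(u_0)+4D^2e(u_1).$$
The functions $F_0,F_1$ do not depend on $t$. Squaring, summing over $t\in S_0$ and applying Lemma 8 proves (2.1). ∎

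**Proof of Corollary 6.** Rescale $a$ so that $b=1/a$ satisfies $|b|\le1$. Sectoriality gives a uniform bound for $G_t=(1+taL)^{-1}a$, and hence for $G_t^*=(\bar b+tL)^{-1}$. For $\psi(z)=z/(1+z)^2$ we have
$$\psi(taL)=G_t\,tL\,G_t\,b,\qquad \psi(taL)^*=\bar b\,G_t^*\,tL\,G_t^* .$$
Theorem 5 gives upper quadratic estimates for $aL$ and its adjoint. By McIntosh's theorem [14], these two estimates imply the stated calculus.

If $\operatorname{Re}a$ has a positive lower bound, then so does $\operatorname{Re}b$. In that case $\|G_t\|\le(\operatorname{ess\,inf}\operatorname{Re}b)^{-1}$, so $aL$ is sectorial. ∎

## 3. Proof of Theorem 1

Write $[f,g]=(Jf,g)$. We use the following facts from Langer's theory [13] (see also [4, §2.1]). They hold when $\rho(A)\neq\emptyset$.

* For a compact interval $\Delta\subset\pm(0,\infty)$, the projection $E(\Delta)$ is $[\cdot,\cdot]$‑self-adjoint and commutes with the resolvent. On its range, $\pm[\cdot,\cdot]$ is a Hilbert inner product in which $A$ is self-adjoint with spectrum in $\Delta$.
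* $A$ is similar to a self-adjoint operator if and only if it is regular at both $0$ and $\infty$.
* If $A$ is regular at $\infty$, it is the direct sum of an operator similar to a self-adjoint one and a bounded operator. If $A$ is regular at $0$, the same holds with a boundedly invertible second summand.

Let $M(t)=\|(tA-i)^{-1}\|$, with $M(t)=\infty$ if $i/t\notin\rho(A)$. Since $A^*=JAJ$, also $M(t)=\|(tA+i)^{-1}\|$. Take $b=-iJ$, so that $G_t=(tA-i)^{-1}J$.

**Step 1. Comparison of $K$ and $M$.** We claim that
$$K(t)\le1+2M(t),\qquad M(t)\le2K(t)+4K(t)^2. \tag{3.1}$$
The identities (2.5) are purely algebraic. They give
$$\|g\|\le(1+2M(t))\big(\|(1-R_t)g\|+\|R_tJg\|\big),$$
which implies the first inequality.

For the second, let $K=K(t)<\infty$, $g\in\operatorname{dom}L$ and $k=(tL\pm iJ)g$. Then
$$t\mathcal E[g]=\operatorname{Re}(k,g)\le\|k\|\|g\|,\qquad\|Jg\|_{*,t}\le\|k\|+\sqrt{t\mathcal E[g]} .$$
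Consequently
$$\|g\|\le K\|k\|+2K\sqrt{\|k\|\|g\|}\le(K+2K^2)\|k\|+\tfrac12\|g\| .$$
So $tL-iJ$ and its adjoint are both bounded below. This proves (3.1).

**Step 2. Regularity implies the resolvent bound.** By the third fact above, regularity at $\infty$ gives $M(t)=O(1)$ as $t\to0$. Regularity at $0$ gives $M(t)=O(1)$ as $t\to\infty$.

**Step 3. The resolvent bound implies regularity.** Suppose $M(t)\le M$ on $S$, where $M\ge1$ and $S$ is $(0,t_0)$ or $(t_0,\infty)$. Put
$$\Psi_t=tA(tA-i)^{-2}=G_t\,tL\,G_tJ,\qquad B_t=\tfrac12\big((tA-i)^{-1}+(tA+i)^{-1}\big).$$
We have $[B_tg,g]=t\mathcal E[(tA-i)^{-1}g]\ge0$. Hence the quadratic form $\mathfrak q_t(f)=[B_t\Psi_tf,\Psi_tf]$ satisfies
$$0\le\mathfrak q_t(f)\le M\|\Psi_tf\|^2.$$

Let $\Delta$ be a compact interval not containing $0$, and write $E=E(\Delta)$. By the first fact above,
$$\mathfrak q_t(f)=\mathfrak q_t(Ef)+\mathfrak q_t((1-E)f)\ge\mathfrak q_t(Ef)=\int_\Delta\theta(t|\lambda|)\,d\nu(\lambda).$$
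Here $\theta(s)=s^3/(1+s^2)^3$, and $\nu$ is a positive measure of total mass $|[Ef,f]|$.

Take $\Delta\subset\{|\lambda|\ge1\}$ if $S=(0,t_0)$, and $\Delta\subset\{|\lambda|\le1\}$ if $S=(t_0,\infty)$. In both cases
$$\int_S\theta(t|\lambda|)\frac{dt}t\ge c:=\int_S\theta(s)\frac{ds}s>0\qquad(\lambda\in\Delta).$$
Theorem 5 now gives $c\,|[Ef,f]|\le CM^9\|f\|^2$. Since $JE$ is self-adjoint, $\|E(\Delta)\|\le CM^9/c$.

It remains to check the kernel condition when $S=(t_0,\infty)$. If $A^2f=0$, then $Af+iyf=y^2(A-iy)^{-1}f\to0$ as $y\downarrow0$. So $Af=0$.

This proves the local statements and the implication 2⇒1. The implication 1⇒2 is immediate, and 2⇔3 follows from (3.1). ∎

## 4. Proof of Theorem 2

In this section $r\in L^1_{\rm loc}(\Omega)$ may vanish on a set of positive measure, provided $m(\Omega)>0$. We need this generality for Theorem 4. We read (1.2) as an inequality for $g\in H^1_c(\Omega)$, with $\|g\|^2=\int|g|^2dm$, $\mathcal E[g]=\int|g'|^2dx$ and
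$$\|Jg\|_{*,t}=\sup\Big\{\Big|\int g\bar\psi\,r\,dx\Big|:\ \psi\in H^1_c(\Omega),\ \|\psi\|^2+t\mathcal E[\psi]\le1\Big\}.$$
When $r\ne0$ a.e., this gives the same $K(t)$ as before, because $H^1_c(\Omega)$ is a form core. Theorem 2 follows at once from Theorem 1 and the next proposition.

**Proposition 9.**

*(a) If $K(t)\le K$ with $K\ge1$, then $\omega(I)\ge1/(23K^2)$ for all admissible $I$ with $\tau(I)=8K^2t$.*

*(b) If $0<\delta\le1$ and $\omega(I)\ge\delta$ for all admissible $I$ with $\tau(I)=t$, then $K(t)\le C/\delta$ with an absolute constant $C$.*

*Proof of (a).* Let $g$ be continuous, equal to $1$ on $I$, zero outside $3I$, and linear in between. Then
$$\|g\|^2\ge m(I),\qquad K\sqrt{t\mathcal E[g]}=K\sqrt{2t/|I|}=\tfrac12\sqrt{m(I)}.$$
So (1.2) gives $\|Jg\|_{*,t}\ge\sqrt{m(I)}/(2K)$.

Suppose that
$$\int_{3I}\big(|\psi|^2|r|+t|\psi'|^2\big)dx\le1. \tag{4.1}$$
At some point of $I$ we have $|\psi|\le m(I)^{-1/2}\le(|I|/8t)^{1/2}$. Hence $|\psi|\le2(|I|/t)^{1/2}$ on $3I$, and so $\|(g\psi)'\|_{L^2(dx)}\le4t^{-1/2}$. Let $c$ be the mean of $W$ on $3I$. Integration by parts gives
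$$\Big|\int g\bar\psi\,r\,dx\Big|=\Big|\int_{3I}(W-c)(g\bar\psi)'dx\Big|\le4\,\omega(I)\,m(I)\sqrt{|I|/t}=4\sqrt8\,K\,\omega(I)\sqrt{m(I)} .$$
Comparing the two bounds proves (a), since $8\sqrt8<23$.

*Proof of (b).* The measure $m$ need not be doubling. We first select intervals on which it is.

**Step 1. Selection of intervals.** Call a compact interval $I\subset\Omega$ *critical* if $\tau(I)=t$. Call it *minimal* if, in addition, $5I\subset\Omega$ and $5I$ contains no critical interval of length at most $|I|/2$.

Let $I$ be minimal, and split $3I$ into six intervals of length $|I|/2$. Each has $\tau<t$, since otherwise it would contain a critical interval. Thus
$$m(3I)\le12\,m(I). \tag{4.2}$$
If $I$ and $I'$ are minimal and $3I\cap3I'\neq\emptyset$, then $|I|<2|I'|$. Otherwise $I'\subset5I$, contrary to the minimality of $I$.

Choose a maximal family $\{I_k\}$ of minimal intervals with pairwise disjoint triples, and let $z_k$ be their centres. The $z_k$ do not accumulate in $\Omega$. Indeed, along such a sequence disjointness would force $|I_k|\to0$, and hence $\tau(I_k)\to0$. So the set
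$$Z=\{z_k\}\cup(\mathbb R\setminus\Omega)$$
is closed. Let $d(x)=\operatorname{dist}(x,Z)$. We claim that
$$d(x)\le10|I|\quad\text{if $I$ is critical with centre }x. \tag{4.3}$$

This is clear if $10I\not\subset\Omega$. Otherwise put $I^0=I$. Whenever $I^j$ is not minimal, choose a critical $I^{j+1}\subset5I^j$ with $|I^{j+1}|\le|I^j|/2$. Summing a geometric series shows that every $5I^j$ lies in $10I$. The process stops, because
$$2^jm(I)\le m(I^j)\le m(10I)<\infty.$$
We obtain a minimal $I'\subset10I$ with $|I'|\le|I|$. By maximality, $3I'$ meets some $3I_k$, and then $|I_k|<2|I|$. Hence $|x-z_k|\le(5+\frac32+3)|I|$, which proves (4.3).

In particular $Z\neq\emptyset$, since critical intervals exist when $\Omega=\mathbb R$.

**Step 2. A sampling inequality.** Partition $\mathbb R\setminus Z$ into the maximal dyadic intervals $P$ with $\operatorname{dist}(P,Z)\ge10|P|$. Then $d\le22|P|$ on $P$. Also $|P|\,m(P)\le t$, since otherwise a shorter concentric critical interval would violate (4.3).

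Let $f\in H^1_c(\Omega)$ vanish on $Z$. Then
$$\int_P|f|^2dm\le\frac t{|P|}\sup_P|f|^2\le Ct\int_P\Big(\frac{|f|^2}{d^2}+|f'|^2\Big)dx .$$
Hardy's inequality on the components of $\mathbb R\setminus Z$ gives $\int|f|^2d^{-2}dx\le4\mathcal E[f]$. Therefore
$$\|f\|^2\le Ct\,\mathcal E[f]. \tag{4.4}$$

Now let $g\in H^1_c(\Omega)$, and consider the finite sum
$$\Sigma=\sum_k|g(z_k)|^2m(I_k).$$
Let $g_1=\sum_k g(z_k)\chi_k$, where $\chi_k$ is the tent function of height $1$ on $I_k$. Since $t/|I_k|=m(I_k)$, we have $\|g_1\|^2+t\mathcal E[g_1]\le5\Sigma$. Applying (4.4) to $g-g_1$ yields
$$\|g\|^2\le C\big(t\mathcal E[g]+\Sigma\big). \tag{4.5}$$

**Step 3. A test function.** Let $c_k$ be the mean of $W$ on $3I_k$. Define $\varphi_k\in H^1_0(3I_k)$ by
$$\varphi_k'=-\frac{W-c_k}{|I_k|^{1/2}\,\|W-c_k\|_{L^2(3I_k,dx)}} .$$
Then
$$t\mathcal E[\varphi_k]=m(I_k),\qquad|\varphi_k|\le1,\qquad\int\varphi_kr\,dx=\omega(I_k)m(I_k)\ge\delta\,m(I_k).$$
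Put $\psi=\sum_kg(z_k)\varphi_k$. By (4.2), $\|\psi\|^2+t\mathcal E[\psi]\le13\Sigma$. On $3I_k$ we have
$$|g-g(z_k)|^2\le\tfrac32|I_k|\int_{3I_k}|g'|^2dx.$$
Using (4.2) again and the Cauchy–Schwarz inequality,
$$\delta\Sigma\le\Big|\int g\bar\psi\,r\,dx\Big|+\sum_k|g(z_k)|\int_{3I_k}|g-g(z_k)|\,dm\le\sqrt\Sigma\Big(\sqrt{13}\,\|Jg\|_{*,t}+15\sqrt{t\mathcal E[g]}\Big).$$
Substituting this bound for $\Sigma$ in (4.5) proves (b). ∎

## 5. Proof of Theorem 3

Normalize $W(0)=0$, so that $W(\pm x)=W_\pm(x)\ge0$. We need four estimates for admissible intervals.

**(i)** *If $0\notin2I$, then $\omega(I)^2\ge1/8$.*

Indeed, $W$ is monotone on $2I$. For every $c$ we therefore have $|W-c|\ge m(I)/2$ on one component of $2I\setminus I$.

**(ii)** *If $0\in2I$ and $x=|I|/4$, then $\omega(I)^2\ge\varepsilon(1-\kappa_\varepsilon(x))^2/64$.*

Write $3I=[-\alpha_-,\alpha_+]$, where $\alpha_\pm\ge2x$, and let $\mu=\max_\pm W_\pm(\alpha_\pm-x)$. Then $m(I)\le2\mu$. Inside $3I$ we have $W\ge\mu$ on an interval of length $x$, and $W\le\kappa_\varepsilon(x)\mu$ on an interval of length $\varepsilon x$. On one of these two intervals, $|W-c|\ge(1-\kappa_\varepsilon(x))\mu/2$.

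**(iii)** *If $0\in2I$ and $|I|\ge\eta>0$, then $\omega(I)\ge c_\eta/\tau(I)$, with $c_\eta>0$ independent of $I$.*

Indeed, $3I\supset[-\eta/2,\eta/2]$, so
$$\omega(I)^2\tau(I)^2\ge\eta\min_c\int_{-\eta/2}^{\eta/2}|W-c|^2dx>0.$$

**(iv)** *If $3I=[-x,x]$, $\varepsilon\le1/3$ and $\kappa_\varepsilon(x)\ge1-\varepsilon$, then $\omega(I)^2\le6\varepsilon$.*

Let $\mu=\max_\pm W_\pm(x)$. Then $|W-\mu|\le\mu$ on $3I$, and $|W-\mu|\le\varepsilon\mu$ on $3I\setminus[-\varepsilon x,\varepsilon x]$. So $\int_{3I}|W-\mu|^2\le4\varepsilon x\mu^2$. On the other hand, $m(I)\ge2(1-\varepsilon)\mu\ge\mu$.

*The resolvent set.* Intervals with $0\in2I$ and $\tau(I)=1$ have lengths bounded below. By (i), (iii) and Proposition 9(b), $K(1)<\infty$. Hence $i\in\rho(A)$ by (3.1).

*Necessity.* Suppose the condition on $\kappa_\varepsilon$ fails as $x\to0$. Choose $\varepsilon_n\to0$ and $x_n\to0$ with $\kappa_{\varepsilon_n}(x_n)\ge1-\varepsilon_n$. The intervals in (iv) satisfy $\omega\to0$ and $\tau\to0$. By Theorem 2, $A$ is not regular at $\infty$. If $\Omega=\mathbb R$, the same argument with $x_n\to\infty$ gives $\tau\to\infty$ and handles the point $0$.

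*Sufficiency at $\infty$.* Consider intervals with $\tau(I)\le1$. Estimate (i) covers those with $0\notin2I$. Among the others, (ii) covers the short ones and (iii) covers the rest.

*Sufficiency at $0$.* By (i), only intervals with $0\in2I$ matter. If $\Omega=\mathbb R$, then $\tau(I)\to\infty$ forces $|I|\to\infty$, and (ii) applies.

If $\Omega\neq\mathbb R$, these intervals have bounded length, because $[-|I|/2,|I|/2]\subset\Omega$. Each $x\in I$ satisfies $|x|\le\frac32|I|$, so $\frac53x\in3I\subset\Omega$. Hence all these intervals lie in one compact subset of $\Omega$, and $\tau(I)$ is bounded. Theorem 2 gives regularity at $0$. ∎

## 6. Proof of Theorem 4

The operator $L$ is bounded below and has compact resolvent. Eigenvectors of $A$ with eigenvalues in the open upper half-plane are mutually $[\cdot,\cdot]$‑orthogonal and neutral, so $(Lf,f)=0$ on their span. As $L$ has only finitely many nonpositive eigenvalues, this span is finite-dimensional. Since $L-\lambda J$ is Fredholm of index zero, $\rho(A)\neq\emptyset$.

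We use two known facts about operators $JL$ with nonempty resolvent set, where $L$ is bounded below and has compact resolvent.

* $JL$ is definitizable. It has a Riesz basis of root vectors if and only if $\infty$ is not a singular critical point [6, §1 and Proposition 4.1].
* For fixed $J$, whether $\infty$ is singular depends only on the form domain of $L$ [3, Corollary 3.6].

In the coupled case, multiplication by $e^{-ix\arg\gamma}$ is unitary, commutes with $J$, and replaces $\gamma$ by $|\gamma|$. So we may assume $\gamma>0$. In either case we may take the form to be $\int_0^1|g'|^2dx$ on $V$, and then (H) holds.

By Theorem 1, the Riesz basis property is equivalent to $K_V(t)=O(1)$ as $t\to0$, where $K_V$ is the constant in (1.2) for $V$. Let $\widetilde K$ be the constant for $H^1_c(\widetilde\Omega)$ and the extended weight.

**Separated type.** The restrictions to $(0,1)$ of functions in $H^1_c(\widetilde\Omega)$ are dense in $V$. Restriction does not increase $\mathcal E$. Conversely, each such restriction has compactly supported extensions with arbitrarily small additional energy, because the added intervals are half-lines. They carry no mass. Hence $K_V=\widetilde K$, and Proposition 9 finishes the proof.

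**Coupled type.** Extend $g\in V$ to $\widetilde\Omega$ by $g(1+\gamma^2x)=\gamma g(x)$. The extension is continuous at $1$. The integrals of $|g'|^2$, $|g|^2|r|$ and $g\bar\psi r$ agree over corresponding parts of the two copies of $(0,1)$.

Call a compact interval $U\subset\widetilde\Omega$ *short* if it contains no pair $x,\ 1+\gamma^2x$. For short $U$, this correspondence identifies $H^1_0(U)$ with a subspace of $V$ and preserves the three integrals.

Suppose $K_V(t)=O(1)$ as $t\to0$. The extended weight is nonzero a.e. on the bounded interval $\widetilde\Omega$, so $\tau(I)\to0$ forces $|I|\to0$. In particular, $3I$ is short when $\tau(I)$ is small. The proof of Proposition 9(a) uses only one function $g\in H^1_0(3I)$ and the local bound (4.1). It therefore applies to $K_V$, and gives $\liminf_{\tau(I)\to0}\omega(I)>0$.

Conversely, this condition gives $\widetilde K(t)=O(1)$ as $t\to0$, by Proposition 9(b). The short intervals
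$$U_1=[\tfrac18,\tfrac78],\qquad U_2=[\tfrac34,1+\tfrac14\gamma^2]$$
cover the circle obtained by identifying $0$ and $1$. Take a Lipschitz partition of unity $\chi_1,\chi_2$ subordinate to their interiors. Since $m(U_j)>0$,
$$\int_{U_j}|(\chi_jf)'|^2dx\le C\int_{U_j}\big(|f'|^2+|f|^2|r|\big)dx .$$
Apply (1.2) on $\widetilde\Omega$ to $\chi_jg\in H^1_0(U_j)$. In the pairing, move $\chi_j$ onto the test function, which then lies in $V$. For small $t$ we obtain
$$\|g\|\le\|\chi_1g\|+\|\chi_2g\|\le C\Big(\sqrt{t\mathcal E[g]}+\sqrt t\,\|g\|+\|Jg\|_{*,t}\Big),\qquad g\in V,$$
with the norms on the right taken for the problem on $(0,1)$. Absorbing the middle term gives $K_V(t)=O(1)$. ∎

## 7. Examples and complements

### 7.1. Infinitely many turning points

Let $|r|=1$ on $(0,1)$, with Dirichlet conditions. Then $W$ is $1$‑Lipschitz. So $\inf\omega>0$ as soon as every interval $I$ contains an interval $I'$ with $|\int_{I'}r|\ge\delta|I|$, for a fixed $\delta>0$.

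Thus $r=\operatorname{sgn}\sin\log x$ has the Riesz basis property. The weight $r=\operatorname{sgn}\sin(1/x)$ does not: here $W(x)=O(x^2)$, so $\omega([2x,3x])=O(x)$.

The Riesz basis property can hold even when $r$ *changes sign in every interval*. Put
$$\ell_1=1,\qquad \ell_{n+1}=2^{-n-6}\ell_n,\qquad Y_n=\ell_n\mathbb Z+[0,\ell_{n+1}),\qquad r(x)=(-1)^{\#\{n:\,x\in Y_n\}}.$$
The exponent is finite a.e. by the Borel–Cantelli lemma. Suppose $\ell_{n+1}\le|I|<\ell_n$. The sets $Y_1,\dots,Y_n$ cut $I$ into at most three intervals, and the later sets cover at most $|I|/64$ of it. Hence $\delta=1/4$ works. The same covering bound shows that $r$ has opposite predominant signs on the first two subintervals of length $\ell_{n+1}$ of each $[j\ell_n,(j+1)\ell_n)$.

### 7.2. Schrödinger operators

Let $A=(\operatorname{sgn}x)(-d^2/dx^2+q)$ on $\mathbb R$, with $q\in L^1_{\rm loc}$ and $L\ge0$. After (1.3) with $x_0=0$, the weight is $\pm\phi^4$. By Theorem 3, $A$ is regular at $\infty$. It is similar to a self-adjoint operator whenever $\int\phi^{-2}$ converges at one end, or $\phi$ is bounded above and away from zero.

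One of these alternatives always holds if $q$ is periodic, or if $\int(1+|x|)|q|\,dx<\infty$. This recovers the corresponding similarity theorems of [11]. Theorem 3 also decides every other case.

### 7.3. Higher dimensions

**Corollary 10.** *Let $\mathbf a$ be a bounded, measurable, real symmetric, uniformly elliptic matrix function on $\mathbb R^n$. Let $r$ be real with $r,1/r\in L^\infty$. Then $-r^{-1}\operatorname{div}\mathbf a\nabla$ is similar to a self-adjoint operator if and only if there is $\delta>0$ such that every cube $P$ contains a cube $P'$ with $|\int_{P'}r|\ge\delta|P|$.*

This is the para-accretivity condition of David, Journé and Semmes [7].

*Proof.* By Theorem 1, similarity is equivalent to the following inequality for all $\ell>0$ and $g\in H^1(\mathbb R^n)$:
$$\|g\|_2\le C\Big(\ell\|\nabla g\|_2+\sup\Big\{\Big|\int g\bar\psi r\Big|:\|\psi\|_2^2+\ell^2\|\nabla\psi\|_2^2\le1\Big\}\Big). \tag{7.1}$$

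Assume the condition, and tile $\mathbb R^n$ by cubes $P$ of side $\ell$. Smoothing $\pm1_{P'}$ gives real functions $\varphi_P\in C_c^\infty(P)$ with
$$|\varphi_P|\le1,\qquad|\nabla\varphi_P|\le C/\ell,\qquad\int\varphi_Pr\ge\delta|P|/2.$$
Let $g_P$ be the mean of $g$ on $P$. Testing with $\psi=\sum g_P\varphi_P$ and using Poincaré's inequality bounds $(\sum|g_P|^2|P|)^{1/2}$ by the right side of (7.1). A second use of Poincaré's inequality gives (7.1).

Suppose the condition fails, on cubes $P_j$ with $\delta=1/j$. Rescale each $P_j$ to the unit cube. The rescaled weights $r_j$ tend weak‑* to $0$ there. If (7.1) held for $r$, it would hold for every $r_j$ with the same constant. Fix a nonzero smooth $g$ supported in the unit cube. By Rellich's theorem, $gr_j\to0$ in $H^{-1}(\mathbb R^n)$. Hence $\|g\|_2\le C\ell\|\nabla g\|_2$ for all $\ell>0$, which is impossible. ∎

### 7.4. Positivity cannot be dropped from Theorem 1

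We adapt the standard construction of counterexamples from conditional bases. On the circle let
$$w(x)=\Big|\frac{e^{ix}-i}{e^{ix}+i}\Big|^{1/2},\qquad H=L^2(w\,dx),\qquad (Jf)(x)=\frac{f(-x)}{w(x)} .$$
Since $w(-x)=1/w(x)$, we have $J=J^*=J^{-1}$. So $J$ is multiplication by $\pm1$ in a suitable orthonormal basis.

Let $A$ be the inverse of the bounded injective operator $f\mapsto\sum2^{-|n|}\hat f(n)e^{-inx}$. Then $L=JA$ is positive and self-adjoint, and
$$y(A-iy)^{-1}f=\sum_n\frac{y2^{|n|}}{4^{|n|}+y^2}\hat f(n)e^{-inx}+i\sum_n\frac{y^2}{4^{|n|}+y^2}\hat f(n)e^{inx}.$$
The multipliers in the first sum are absolutely summable, uniformly in $y$. The second sum is uniformly bounded by summation by parts, because $w$ is an $A_2$ weight and so the Fourier partial sums are uniformly bounded on $H$ [9]. Thus condition 2 of Theorem 1 holds.

If $A$ were similar to a self-adjoint operator, then $\operatorname{sgn}A$ would be bounded. On trigonometric polynomials it is the reflection $f(x)\mapsto f(-x)$, which is unbounded on $H$.

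## References

1. R. Beals, *Indefinite Sturm–Liouville problems and half-range completeness*, J. Differential Equations 56 (1985), 391–407.
2. A. Carbonaro, O. Dragičević, *Functional calculus for generators of symmetric contraction semigroups*, Duke Math. J. 166 (2017), 937–974.
3. B. Ćurgus, *On the regularity of the critical point infinity of definitizable operators*, Integral Equations Operator Theory 8 (1985), 462–488.
4. B. Ćurgus, V. Derkach, C. Trunk, *Indefinite Sturm–Liouville operators in polar form*, arXiv:2101.00104.
5. B. Ćurgus, A. Fleige, A. Kostenko, *The Riesz basis property of an indefinite Sturm–Liouville problem with non-separated boundary conditions*, Integral Equations Operator Theory 77 (2013), 533–557.
6. B. Ćurgus, H. Langer, *A Krein space approach to symmetric ordinary differential operators with an indefinite weight function*, J. Differential Equations 79 (1989), 31–61.
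7. G. David, J.-L. Journé, S. Semmes, *Opérateurs de Calderón–Zygmund, fonctions para-accrétives et interpolation*, Rev. Mat. Iberoamericana 1 (1985), no. 4, 1–56.
8. X. T. Duong, E. M. Ouhabaz, *Complex multiplicative perturbations of elliptic operators: heat kernel bounds and holomorphic functional calculus*, Differential Integral Equations 12 (1999), 395–418.
9. R. Hunt, B. Muckenhoupt, R. Wheeden, *Weighted norm inequalities for the conjugate function and Hilbert transform*, Trans. Amer. Math. Soc. 176 (1973), 227–251.
10. I. M. Karabash, A. S. Kostenko, *Indefinite Sturm–Liouville operators with the singular critical point zero*, Proc. Roy. Soc. Edinburgh Sect. A 138 (2008), 801–820.
11. I. M. Karabash, A. S. Kostenko, M. M. Malamud, *The similarity problem for J‑nonnegative Sturm–Liouville operators*, J. Differential Equations 246 (2009), 964–997.
12. A. Kostenko, *The similarity problem for indefinite Sturm–Liouville operators and the HELP inequality*, Adv. Math. 246 (2013), 368–413.
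13. H. Langer, *Spectral functions of definitizable operators in Krein spaces*, Lecture Notes in Math. 948, Springer, 1982, 1–46.
14. A. McIntosh, *Operators which have an $H_\infty$ functional calculus*, Proc. Centre Math. Anal. Austral. Nat. Univ. 14 (1986), 210–231.
15. A. McIntosh, A. Nahmod, *Heat kernel estimates and functional calculi of $-b\Delta$*, Math. Scand. 87 (2000), 287–319.
16. A. I. Parfenov, *On an embedding criterion for interpolation spaces and application to indefinite spectral problems*, Siberian Math. J. 44 (2003), 638–644.
17. A. I. Parfenov, *The Ćurgus condition in indefinite Sturm–Liouville problems*, Mat. Tr. 7 (2004), no. 1, 153–188.
18. S. G. Pyatkov, *Elliptic eigenvalue problems involving an indefinite weight function*, Siberian Adv. Math. 10 (2000), no. 4, 134–150.
19. S. Semmes, *Square function estimates and the $T(b)$ theorem*, Proc. Amer. Math. Soc. 110 (1990), 721–726.
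20. H. Volkmer, *Sturm–Liouville problems with indefinite weights and Everitt's inequality*, Proc. Roy. Soc. Edinburgh Sect. A 126 (1996), 1097–1112.
21. F. Nazarov, S. Treil, *The hunt for a Bellman function: applications to estimates of singular integral operators and to other classical problems in harmonic analysis*, St. Petersburg Math. J. 8 (1997), 721–824.
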